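\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{zerothm}{Theorem \ref{zero}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\begin{center}
{\bf Rigid-Analytic Rational Six-Spheres, Enriques Involutions,\\
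and Supersingular K3 Surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip .5cm

\centerline{\bf Abstract}
\noindent For every prime $p\geq 5$ we construct a smooth proper
rigid-analytic threefold, over a local field of characteristic $p$, which has
trivial canonical bundle and the $\ell$-adic Betti numbers of the six-sphere.
We then prove that no smooth proper threefold over a $p$-adic field has the
$p$-adic Betti numbers of the six-sphere. This decides the non-archimedean
analog of Hopf's problem, with rational coefficients, in all residue
characteristics other than $2$ and $3$.

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n>0$ with the rational
cohomology of the sphere $S^{2n}$. Three things are known about this situation.
\begin{description}
\item[(1)] The dimension is $1$ or $3$. This is due to Borel and Serre
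 \cite{BS} for spheres; see \cite{AM} for the general case.
\item[(2)] If $n=3$ then $X$ is neither K\"ahler nor Moishezon, because
 $b_2(X)=0$.
\item[(3)] The case $n=3$ occurs. Indeed, Hopf's problem of finding a complex
 structure on $S^6$ has recently been solved; see \cite{En}, \cite{Vi}.
\end{description}

Smooth proper analytic spaces which are not algebraic also exist over a
non-archimedean field, and so one may ask whether a threefold of this kind can
have the Betti numbers of $S^6$. We call such a threefold a rational six-sphere
[Definition \eqref{sphere}]. The answer depends on the characteristic of the
field:

\begin{mainthm}
Let $p\geq 5$ be a prime. Then, for some power $q$ of $p$, there is a rational
six-sphere over $\FF_q((t))$ with trivial canonical bundle.
\end{mainthm}

\begin{zerothm}
There is no rational six-sphere over a finite extension of $\Q_p$.
\end{zerothm}

In particular, Theorem \eqref{main} gives smooth proper threefolds with trivial
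canonical bundle and $b_3=0$ in every characteristic $p\geq 5$. Over $\C$ there
are none, since a holomorphic volume form has a non-zero cohomology class.
Projective examples were found by Hirokado \cite{Hi} and Schr\"oer \cite{Sr} in
characteristics $2$ and $3$, and Cynk and van Straten \cite{CvS} constructed
algebraic spaces with this property for a further finite list of primes. All
of these have $b_2>0$, as does any smooth proper algebraic space of positive
dimension.

\begin{remark}
Theorem \eqref{main} is a statement about rational cohomology. Our threefolds
are not simply connected, and we do not decide whether the \'etale homotopy
type of $S^6$ occurs in characteristic $p$. The characteristics $2$ and $3$
also remain open. We know of no earlier treatment of the non-archimedean
problem.
\end{remark}

The threefolds of Theorem \eqref{main} are assembled from annulus bundles over
a K3 surface $S$. They map onto a real interval. At the midpoint the annuli
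degenerate along a rational curve $C\subset S$, and at the two ends they are
folded by two Enriques involutions of $S$. Each end determines a subspace of
dimension $11$ in $H^2(S)$, and the threefold is a rational six-sphere exactly
when these subspaces are complementary. The main work is to arrange this on a
supersingular K3 surface while satisfying the integral relation between $C$ and
the two involutions which the gluing requires.

\begin{remark}
Several ingredients have antecedents over $\C$. If the curve $C$ is omitted,
the bundles are trivial and the involutions are equal, the construction gives
the Enriques Calabi--Yau threefold of \cite{FHSV}, formed with a Tate curve.
Hashimoto and Sano \cite{HS} obtained non-K\"ahler Calabi--Yau threefolds by
twisting a gluing with an automorphism of infinite order of a K3 surface.
Circle bundles over K3 surfaces whose Euler class jumps at the fixed points
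appear in Tolman's work \cite{To} on symplectic circle actions. The failure of
automorphisms of supersingular K3 surfaces to lift to characteristic zero, on
which our argument depends, was studied by Esnault and Oguiso \cite{EO}.
\end{remark}

The paper is organized as follows. In \S2 we collect what we need about annulus
bundles and Enriques involutions. The threefolds are constructed in \S3, and
their Betti numbers are computed in \S4. In \S5 we produce the required
integral relation on a Kummer surface. In \S6 we use strong approximation to
move it into general position, which proves Theorem \eqref{main}. Theorem
\eqref{zero} is proved in \S7, independently of the rest.

We end this section with the basic definition and some conventions.

\begin{definition}\label{sphere}
Let $K$ be a non-archimedean local field with completed algebraic closure
$\KK$. A smooth proper rigid-analytic threefold $X$ over $K$ is a rational
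six-sphere if, for every prime $\ell\neq\operatorname{char}K$, the \'etale
cohomology group $H^i(X_{\KK},\Q_\ell)$ has dimension one for $i=0,6$ and
vanishes for all other $i$.
\end{definition}

In \S\S2--6 we fix a prime $p\geq5$ and put $k=\overline{\FF}_p$. Analytic
spaces are taken in the sense of Berkovich. Whenever finitely many objects over
$k$ are in play, we choose a finite field $\FF_q$ over which they are defined,
put $K=\FF_q((t))$, and write $Z^{\an}$ for the analytification of $Z_K$. The
symbol $H^*$ denotes \'etale cohomology over $k$ or $\KK$ with coefficients in
$\Q_\ell$, $\ell\neq p$. Tate twists are suppressed.

\section{Preliminary Remarks}

We use the following results of \cite{Be} on cohomology over $\KK$ with
coefficients in $\Z/\ell^n$.
\begin{description}
\item[(a)] A variety and its analytification have the same cohomology.
\item[(b)] The stalks of a higher direct image with compact supports are the
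 compactly supported cohomology groups of the geometric fibers.
\item[(c)] Separated smooth spaces satisfy Poincar\'e duality.
\item[(d)] An open annulus $\alpha<|w|<\beta$ over an algebraically closed
 complete extension of $\KK$ has the same cohomology as $\mathbb G_m^{\an}$,
 by restriction.
\end{description}
All the groups with finite coefficients which occur below are finite, so exact
sequences pass to the limit over $n$.

Let $S$ be a K3 surface over $k$. We write $N=\NS(S)=\operatorname{Pic}(S)$.
For a line bundle $L$ on $S$, let $L^\times$ be the complement of the zero
section. The bundle $L^{\an}$ has a canonical continuous norm: a local
generator of $L$ defined over $k$ has norm one at every point whose reduction
lies in its domain. These norms are compatible with tensor products and
pull-backs, and a global section defined over $k$ has norm at most one. Put
$$
  A_L(\alpha,\beta)=\{\,w\in (L^\times)^{\an}\mid \alpha<|w|<\beta\,\},
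  \qquad 0\leq\alpha<\beta\leq\infty .
$$

\begin{lemma}\label{annulus}
Restriction gives an isomorphism $H^*(L^\times)\cong H^*(A_L(\alpha,\beta))$.
If the class $n\in N$ of $L$ is non-zero, then
$$
  H^1(L^\times)=0,\qquad H^2(L^\times)=H^2(S)/\Q_\ell n,\qquad
  \chi(L^\times)=0 .
$$
\end{lemma}

\begin{proof}
By (c) and (d), extension by zero is an isomorphism on the compactly supported
cohomology of each geometric fiber over $S^{\an}$. By (b) and the Leray
spectral sequence, it is an isomorphism on the compactly supported cohomology
of the total spaces. The first assertion now follows from (c) and (a). The
second follows from the Gysin sequence.
\end{proof}

An {\it Enriques involution} of $S$ is an involution $\iota$ without fixed
points. We associate to it the lattice
$$
  M(\iota)=(1-\iota)N .
$$
Thus $M(\iota)$ lies in the anti-invariant sublattice of $N$ and contains twice
that sublattice.

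\begin{lemma}\label{enriques}
Let $\iota$ be an Enriques involution. Then $\iota$ acts by $-1$ on
$H^0(S,\Omega^2)$, and its invariant and anti-invariant subspaces in $H^2(S)$
have dimensions $10$ and $12$. The lattice $M(\iota)$ is negative definite and
contains no class of a curve.
\end{lemma}

\begin{proof}
The first assertion holds because $\chi(\OO_{S/\iota})=1$. The second holds
because the Lefschetz number of $\iota$ is zero. Finally, $M(\iota)$ is
orthogonal to an invariant ample class.
\end{proof}

\begin{lemma}\label{fold}
Let $\iota$ be an Enriques involution, let $L$ have class in $M(\iota)$, and
put $r=|t|^{-1}>1$. Then $\iota$ lifts to an involution $\tau$ of $L^\times_K$
which, in local trivializations of $L$, sends the fiber coordinate to a unit on
the base times its inverse, and which satisfies $|\tau(w)|=r^2/|w|$.
\end{lemma}

\begin{proof}
Write $L=P\otimes\iota^*P^{-1}$. A point of $L^\times$ over $z\in S$ is a
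quotient $w=\xi/\xi'$, where $\xi\in P_z$ and $\xi'\in P_{\iota z}$ are
non-zero. Put $\tau(w)=t^{-2}\xi'/\xi\in L_{\iota z}$. The stated properties
follow directly from this formula.
\end{proof}

\section{Gluing Data}

In this section we attach an analytic threefold to the following algebraic
data.

\begin{definition}\label{datum}
A gluing datum on a K3 surface $S$ consists of:
\begin{description}
\item[(1)] two Enriques involutions $\iota_0$ and $\iota_1$;
\item[(2)] classes $n_0\in M(\iota_0)$ and $n_1\in M(\iota_1)$;
\item[(3)] a smooth rational curve $C\subset S$ with $[C]=n_0+n_1$.
\end{description}
\end{definition}

Both $n_0$ and $n_1$ are non-zero by Lemma \eqref{enriques}. For $\nu=0,1$, let
$L_\nu$ be the line bundle of class $n_\nu$, let $\tau_\nu$ be the involution
given by Lemma \eqref{fold}, and abbreviate $A_{L_\nu}$ to $A_\nu$. Choose a
section $s$ of $L_0\otimes L_1$ over $k$ with divisor $C$, and put
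\begin{equation}\label{Y}
  Y=\{\,(w_0,w_1)\in L_0\oplus L_1\mid w_0w_1=s\,\}.
\end{equation}
Since $C$ is smooth, $Y$ is a smooth threefold. The projection to $L_\nu$
identifies the open set $\{w_\nu\neq0\}$ of $Y$ with $L_\nu^\times$. On
$Y^{\an}$ we have $|w_0||w_1|\leq1$. Hence $A_0(1,\infty)$ and $A_1(1,\infty)$
are disjoint open subsets of $Y^{\an}$.

Our threefold has three charts:
\begin{equation}\label{charts}
  U=\{\,|w_0|<r,\ |w_1|<r\,\}\subset Y^{\an},\qquad
  U_\nu=A_\nu(1,r^2)/\tau_\nu\quad(\nu=0,1).
\end{equation}
As $\iota_\nu$ has no fixed points, neither has $\tau_\nu$. So $U_\nu$ is an
open subset of the analytification of the smooth variety
$L^\times_{\nu,K}/\tau_\nu$. The involution $\tau_\nu$ exchanges the disjoint
sets $A_\nu(1,r)$ and $A_\nu(r,r^2)$. Therefore $A_\nu(1,r)$ is an open subset
of both $U$ and $U_\nu$. Let
$$
  X=U_0\cup U\cup U_1
$$
be the space obtained by gluing along $A_0(1,r)$ and $A_1(1,r)$.

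\begin{theorem}\label{proper}
The space $X$ is a geometrically connected, smooth and proper threefold over
$K$ with trivial canonical bundle.
\end{theorem}

\begin{proof}
Each chart is open in the analytification of a smooth threefold, so $X$ is
strictly analytic, smooth and without boundary. To prove that it is proper, we
show that it is separated and compact.

Define $\mu:X\to[-1,1]$ by
$$
  \mu=\log_r\max(1,|w_1|)-\log_r\max(1,|w_0|)\quad\text{on }U
$$
and
$$
  \mu=(-1)^{\nu+1}\min\bigl(\log_r|w_\nu|,\,2-\log_r|w_\nu|\bigr)
  \quad\text{on }U_\nu .
$$
The formulas agree on the overlaps, so $\mu$ is continuous. The charts $U_0$,
$U$, $U_1$ are the inverse images of $[-1,0)$, $(-1,1)$, $(0,1]$. The diagonal
of $X$ lies in the closed subset of $X\times X$ on which the two pull-backs of
$\mu$ agree. That subset is covered by the squares of the three charts, and
each chart is separated. Hence $X$ is separated.

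The inclusion of $U$ and the two quotient maps define a morphism from the open
set $\{|w_0|<r^2,\ |w_1|<r^2\}$ of $Y^{\an}$ to $X$. It maps the compact set
$\{|w_0|\leq r,\ |w_1|\leq r\}$ onto $X$, so $X$ is compact. Over $\KK$ this
compact set is connected, because its fibers over $S^{\an}_{\KK}$ are closed
annuli or pairs of discs meeting in a point. Hence $X$ is geometrically
connected.

Let $\sigma$ generate $H^0(S,\Omega^2)$. In local trivializations of $L_0$ and
$L_1$, the Poincar\'e residue of $\sigma\wedge dw_0\wedge dw_1/(w_0w_1-s)$ is a
nowhere vanishing $3$-form on $Y$. Up to sign it equals
$$
  \Omega=\sigma\wedge\frac{dw_1}{w_1}=-\sigma\wedge\frac{dw_0}{w_0}.
$$
This form is independent of the trivializations, since $\sigma$ has zero
product with every $1$-form on $S$. By Lemmas \eqref{enriques} and
\eqref{fold}, $\tau_\nu$ changes the sign of $\sigma$, and changes the sign of
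$dw_\nu/w_\nu$ modulo $1$-forms on $S$. Thus $\tau_\nu^*\Omega=\Omega$, and
$\Omega$ descends to a nowhere vanishing form on $X$.
\end{proof}

\begin{remark}
The double cover $A_1(1,r^2)\to U_1$ splits over $U\cap U_1$. It therefore
extends to a connected \'etale double cover of $X_{\KK}$.
\end{remark}

\section{Betti Numbers}

Keep the notation of \S3. By Lemma \eqref{enriques}, the subspaces
\begin{equation}\label{V}
  V_\nu=H^2(S)^{\iota_\nu}\oplus\Q_\ell\,n_\nu\subset H^2(S),\qquad\nu=0,1,
\end{equation}
have dimension $11$. Their relative position determines the Betti numbers of
$X$:

\begin{theorem}\label{betti}
Put $d=\dim(V_0\cap V_1)$. Then the Betti numbers $b_0,\dots,b_6$ of $X$ are
$1,0,d,2d,d,0,1$.
\end{theorem}

\begin{corollary}\label{criterion}
Suppose that $N$ has rank $22$ and that
$$
  N_\Q=N_\Q^{\iota_0}\oplus N_\Q^{\iota_1}\oplus\Q n_0\oplus\Q n_1 .
$$
Then $X$ is a rational six-sphere.
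\end{corollary}

The corollary follows from the theorem because, under its hypothesis,
$H^2(S)=N\otimes\Q_\ell$ for every $\ell\neq p$. To prove the theorem we first
treat the charts separately.

\begin{lemma}\label{middle}
We have $H^1(U)=0$ and $\chi(U)=2$. The pull-back $H^2(S)\to H^2(U)$ is an
isomorphism.
\end{lemma}

\begin{proof}
The space $Y^{\an}$ is the union of $U$ and
$A_0(1,\infty)\sqcup A_1(1,\infty)$, and these two sets meet in
$A_0(1,r)\sqcup A_1(1,r)$. Lemma \eqref{annulus} and the Mayer--Vietoris
sequence show that $H^*(Y)\to H^*(U)$ is an isomorphism.

The zero scheme $D$ of $w_0$ on $Y$ is the total space of $L_1|_C$. It is a
smooth divisor with the cohomology of $\PP^1$. Its class is the pull-back of
$n_0$, and its complement is $L_0^\times$. The Gysin sequence of $D$ therefore
gives $H^1(Y)=0$, $\chi(Y)=\chi(L_0^\times)+\chi(D)=2$, and an exact sequence
$$
  0\to\Q_\ell\,[D]\to H^2(Y)\to H^2(S)/\Q_\ell n_0\to0 .
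$$
Hence $H^2(S)\to H^2(Y)$ is an isomorphism.
\end{proof}

\begin{lemma}\label{ends}
We have $H^1(U_\nu)=0$ and $\chi(U_\nu)=0$. Restriction to $A_\nu(1,r)$
identifies $H^2(U_\nu)$ with the subspace $V_\nu/\Q_\ell n_\nu$ of
$H^2(S)/\Q_\ell n_\nu$.
\end{lemma}

\begin{proof}
By Lemma \eqref{annulus}, $H^*(U_\nu)$ is the space of $\tau_\nu$-invariants in
$H^*(L_\nu^\times)$. This gives the assertions on $H^1$ and $H^2$. By the Leray
spectral sequence, the alternating trace of $\tau_\nu$ on $H^*(L_\nu^\times)$
is twice that of $\iota_\nu$ on $H^*(S)$, and so is zero. The alternating trace
of the identity is also zero. Averaging the two gives $\chi(U_\nu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{betti}]
Apply the Mayer--Vietoris sequence to the cover of $X$ by $U$ and
$U_0\sqcup U_1$. The map to the cohomology of the overlaps is surjective in
degree zero, and $H^1$ vanishes on all charts and overlaps. Hence $H^1(X)=0$,
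and $H^2(X)$ is the kernel of the difference map
$$
  H^2(S)\oplus\bigoplus_\nu V_\nu/\Q_\ell n_\nu\longrightarrow
  \bigoplus_\nu H^2(S)/\Q_\ell n_\nu .
$$
This kernel is $V_0\cap V_1$. The same sequence gives $\chi(X)=2$. The
remaining Betti numbers follow from Poincar\'e duality.
\end{proof}

\begin{remark}
On a complex K3 surface, the classes of $\sigma$ and $\bar\sigma$ are
orthogonal to $V_0+V_1$, which forces $d\geq2$. The hypothesis of Corollary
\eqref{criterion} has no complex counterpart.
\end{remark}

\section{Kummer Surfaces}

Let $E$ be a supersingular elliptic curve over $k$, with equation
$$
  z^2=f(x)=x^3+ax+b=(x-e_1)(x-e_2)(x-e_3).
$$
If $b=0$, we number the roots so that $e_3=0$. From now on $S$ is the Kummer
surface of $E\times E$. Since $\End(E)$ has rank $4$, the lattice $N$ has rank
$22$. In this section we prove:

\begin{theorem}\label{exists}
The surface $S$ carries a gluing datum.
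\end{theorem}

The two involutions will differ by a translation in an elliptic fibration, and
$C$ will be a component of a fiber. This datum does not satisfy the hypothesis
of Corollary \eqref{criterion}; we correct that in \S6.

\medskip
We use Inose's fibration (see \cite{KS}). Write $(x,z)$ and $(y,z')$ for the
coordinates on the two factors. The function $u=z/z'$ defines an elliptic
fibration $S\to\PP^1$, whose fiber over $u\neq0,\infty$ is the projective plane
cubic
\begin{equation}\label{cubic}
  Z_u:\qquad f(x)=u^2f(y).
\end{equation}
Let $F\in N$ be the class of a fiber. Number the points of $E[2]$ by
$0,1,2,3$, with $0$ the origin and $i$ the point $(e_i,0)$. Let $R_{ij}$ be the
sixteen exceptional curves on $S$, and let $B_i$, $B'_j$ be the images of
$\{i\}\times E$ and $E\times\{j\}$. For $i,j\geq1$, the curve $R_{ij}$ is the
section given by the base point $(e_i,e_j)$ of \eqref{cubic}. The fibers over
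$0$ and $\infty$ are of type $IV^*$:
$$
  Z_0=3B'_0+\sum_{i=1}^3(2R_{i0}+B_i),\qquad
  Z_\infty=3B_0+\sum_{j=1}^3(2R_{0j}+B'_j).
$$

A line contained in \eqref{cubic} passes through three base points. It is
therefore the graph of an affine map permuting the $e_i$, and this map is
linear because $e_1+e_2+e_3=0$. The remaining reducible fibers are thus as
follows.
\begin{description}
\item[$\bullet$] If $a\neq0$, each of $Z_{\pm1}$ is the union of the line $y=x$
 and a conic, and is of type $I_2$. We put $m=2$.
\item[$\bullet$] If $a=0$, each of $Z_{\pm1}$ is the union of the three lines
 $y^3=x^3$, and is of type $IV$. We put $m=3$.
\item[$\bullet$] If $b=0$, then in addition each of $Z_{\pm\sqrt{-1}}$ is the
 union of the line $y=-x$ and the conic $x^2-xy+y^2+a=0$, and is of type $I_2$.
\end{description}
If $b\neq0$, the Jacobian criterion shows that $Z_{\pm\sqrt{-1}}$ are smooth.

Call a class {\it vertical} if it is an integral combination of fiber
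components. A class $v\in F^\perp\subset N$ has degree zero on the generic
fiber, and translation by it is an automorphism $T_v$ of $S$. This
automorphism depends only on $v$ modulo vertical classes. On the components of
a reducible fiber it acts through the image of $v$ in the component group,
which is the discriminant group of the root lattice of that fiber \cite{SS}.

Suppose that $\eta\in N$ is orthogonal to all fiber components, and let $Q$ be
a section. Then $T_\eta Q-Q-\eta$ is vertical and orthogonal to all fiber
components, so it is a multiple of $F$. The multiple is determined by
$(T_\eta Q)^2=Q^2$. Since sections and vertical classes generate $N$, we obtain
\begin{equation}\label{transvection}
  T_\eta\xi=\xi+(\xi\cdot F)\,\eta
   -\bigl(\xi\cdot\eta+\tfrac12\eta^2\,(\xi\cdot F)\bigr)F,\qquad\xi\in N .
\end{equation}

Finally, let $\rho$ be the involution of $S$ induced by
$(P_1,P_2)\mapsto(-P_2,P_1)$. It sends $(x,y,u)$ to $(y,x,-1/u)$ and $R_{ij}$
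to $R_{ji}$.

\begin{lemma}\label{class}
There are classes $v,\eta,\xi\in F^\perp$ such that:
\begin{description}
\item[(1)] $\rho v-v$ and $mv-\eta$ are vertical;
\item[(2)] $v$ is orthogonal to the components of every fiber other than
 $Z_{\pm1}$, and $\eta$ is orthogonal to the components of every fiber;
\item[(3)] $\eta\cdot\xi=-1$.
\end{description}
\end{lemma}

\begin{proof}
The ring $\End(E)$ is a maximal order in the quaternion algebra ramified at
$p$ and $\infty$. Its trace form
$\langle\phi,\psi\rangle=\phi\hat\psi+\psi\hat\phi$ has determinant $p^2$.

For $\phi\in\End(E)$, let $\Delta_\phi\subset S$ be the image of the graph of
$\phi$, and put $h_\phi=[\Delta_\phi]-[\Delta_{-\phi}]$. The graphs of $\phi$
and $-\phi$ contain the same $2$-torsion points. So the pull-back of $h_\phi$
to the blow-up of $E\times E$ is the difference of the two graphs, which is
twice the component of the graph of $\phi$ orthogonal to the two factors. It
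follows that $h_\phi$ is additive in $\phi$, that it is orthogonal to all
$R_{ij}$, $B_i$, $B'_j$ and hence to $F$, and that
\begin{equation}\label{h}
  h_\phi\cdot\Delta_\psi=-\langle\phi,\psi\rangle,\qquad
  \rho h_\phi=h_{-\hat\phi}=h_\phi-\langle\phi,1\rangle h_1 .
\end{equation}

The lines in the reducible fibers listed above are the curves
$\Delta_\epsilon$ with $\epsilon\in\Aut(E)$. Let $\Lambda\subset\End(E)$ be the
lattice spanned by $\Aut(E)$. It is $\Z$, the Gaussian integers ($b=0$), or the
Eisenstein integers ($a=0$), and it is primitive in $\End(E)$. The class
$h_\lambda$ is vertical for $\lambda\in\Lambda$. Write $\phi'$ for the
projection of $\phi$ to the orthogonal complement of $\Lambda$ in $\End(E)_\Q$.
We claim that $\phi$ and $\psi$ can be chosen so that
\begin{equation}\label{phi}
  m(\phi-\phi')\in\Lambda,\qquad
  c:=m\langle\phi',\psi\rangle\ \text{ is prime to }2m,
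\end{equation}
and so that, if $b=0$, $\phi$ is orthogonal to the automorphisms $\pm\zeta$ of
order four.

Suppose first that $a\neq0$. The trace form is perfect modulo $2$, so we can
choose $\phi$ with $\langle\phi,1\rangle$ odd. If $b=0$ we can also make
$\langle\phi,\zeta\rangle$ even, and then zero by subtracting a multiple of
$\zeta$. Now $2(\phi-\phi')=\langle\phi,1\rangle$, and $\psi=\phi$ gives the
odd number $c=2\langle\phi,\phi\rangle-\langle\phi,1\rangle^2$. Suppose next
that $a=0$. Then $\Lambda$ has determinant $3$, so $3(\phi-\phi')\in\Lambda$
for every $\phi$. The integral form $3\langle\phi',\psi\rangle$ on the rank two
lattice $\End(E)/\Lambda$ has determinant $3p^2$. It is therefore non-zero
modulo $2$ and modulo $3$, and so takes a value prime to $6$. This proves the
claim.

Next put
$$
  \kappa=(R_{11}+R_{23}+R_{32})-(R_{22}+R_{13}+R_{31}).
$$
This class is fixed by $\rho$. Its coefficient matrix is the difference of the
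permutation matrices of $(23)$ and $(13)$. The row and column sums vanish, so
$\kappa$ is orthogonal to the components of $Z_0$ and $Z_\infty$. A line
$\Delta_\epsilon$ meets the sections $R_{i\pi(i)}$, where $\pi$ is an even
permutation or $(12)$. Each such $\pi$ agrees with $(23)$ and with $(13)$ in
the same number of places. Hence $\kappa$ is orthogonal to these lines, and so
to every fiber component.

Define
$$
  v=h_\phi+2\kappa,\qquad \eta=h_{m\phi'}+2m\kappa .
$$
Assertions (1) and (2) follow from \eqref{h}, \eqref{phi} and the choice of
$\phi$. The classes $R_{11}-R_{33}$ and
$\Delta_\psi-(\Delta_\psi\cdot F)R_{33}$ lie in $F^\perp$. The product of
$\eta$ with the first is $-4m$, and its product with the second is congruent to
$-c$ modulo $2m$. These two integers are coprime, which gives (3).
\end{proof}

\begin{lemma}\label{free}
There is an Enriques involution $\iota_0$ which exchanges $Z_1$ and $Z_{-1}$,
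such that $\iota_1=T_v\iota_0$ is also an Enriques involution.
\end{lemma}

\begin{proof}
For $j=1,2,3$, let $\pi_j$ send a point of the generic fiber to the third point
of the cubic on the line joining it to $R_{jj}$. As $S$ is minimal, $\pi_j$ is
an involution of $S$. It commutes with $\rho$, and it acts by $-1$ on $F^\perp$
modulo vertical classes. Put $\iota_0=\pi_j\rho$. By part (1) of Lemma
\eqref{class} we have $\iota_0T_v\iota_0=T_{-v}$, so $\iota_1$ is an
involution. Both $\iota_0$ and $\iota_1$ cover $u\mapsto-1/u$. Their fixed
points therefore lie on the two fibers $Z_{\pm\sqrt{-1}}$, each of which is the
cubic $f(x)+f(y)=0$. We choose $j$ so that there are none.

Suppose that $b\neq0$, so that this cubic is smooth. The involution $\rho$
fixes the point $o=(1:-1:0)$ and exchanges the two other points on each line
$x+y=\text{const}$ through $o$. Hence $o$ is a flex, and $\rho$ is inversion
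for the group law with origin $o$. The other fixed points $R_{11}$, $R_{22}$,
$R_{33}$ of $\rho$ are then the three points of order two, and $\iota_0$ acts
as translation by $R_{jj}$. Thus $\iota_0$ has no fixed points. On each of the
two fibers $\iota_1$ also acts as a translation, and this translation is
trivial for at most one value of $j$. One of the three values therefore works
for both fibers.

Suppose that $b=0$, and take $j=1$. The point $R_{11}$ lies on the conic and
not on the line. So $\pi_1$ exchanges the two components and fixes the two
nodes, while $\rho$ preserves the components and exchanges the nodes. By part
(2) of Lemma \eqref{class}, $T_v$ acts through the identity component of the
fiber, and so preserves each component and each node. Both $\iota_0$ and
$\iota_1$ therefore exchange the components and exchange the nodes, and neither
has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{exists}]
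Put $g=T_v=\iota_1\iota_0$. By Lemma \eqref{class}, $g^m=T_\eta$, and $g$
preserves each component of each fiber other than $Z_{\pm1}$.

We first show that $g$ permutes the $m$ components of $Z_1$ cyclically, and
likewise those of $Z_{-1}$. Otherwise, since $m$ is prime, $v$ has trivial
image in the component group of one of these fibers. As $\rho v-v$ is
vertical, the same holds for the other. Then $v$ differs by a vertical class
from a class $v_0\in N$ orthogonal to all fiber components, and $\eta-mv_0$ is
a multiple of $F$. This makes $\eta\cdot\xi=-1$ divisible by $m$, which is
absurd.

Translations fix divisor classes of degree zero on the generic fiber, so
$g\xi-\xi$ is vertical. It is orthogonal to every fiber component preserved by
$g$. Its part on each fiber other than $Z_{\pm1}$ is thus an integral multiple
of $F$, and we may write
$$
  g\xi-\xi=\sum_\Theta d_\Theta\,[\Theta],\qquad d_\Theta\in\Z,
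$$
where $\Theta$ runs over the components of $Z_1$ and $Z_{-1}$. Apply
$1+g+\dots+g^{m-1}$ to both sides. The right side becomes
$(\sum d_\Theta)F$. By \eqref{transvection}, the left side becomes
$T_\eta\xi-\xi=F$. Hence $\sum d_\Theta=1$.

Let $C$ be one of the curves $\Theta$, and put $M=M(\iota_0)+M(\iota_1)$. The
group generated by $\iota_0$ and $\iota_1$ acts trivially on $N/M$, and it
permutes the curves $\Theta$ transitively. In $N/M$ we therefore have
$$
  [C]=\sum_\Theta d_\Theta[\Theta]=g\xi-\xi=0 .
$$
So $[C]=n_0+n_1$ with $n_\nu\in M(\iota_\nu)$.
\end{proof}

\section{General Position}

We can now prove the main result.

\begin{theorem}\label{main}
Let $p\geq 5$ be a prime. Then, for some power $q$ of $p$, there is a rational
six-sphere over $\FF_q((t))$ with trivial canonical bundle.
\end{theorem}

The plan is to move $\iota_1$ and $C$ by automorphisms of $S$. Once the
invariant subspaces of the two involutions meet in zero, the lattice
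$M(\iota_0)+M(\iota_1)$ has finite index in $N$. The condition that it contain
$[C]$ is then a congruence, and can be handled one prime at a time.

We use two published results. The first says that every supersingular K3
surface in odd characteristic has an automorphism whose characteristic
polynomial on the N\'eron--Severi lattice is irreducible over $\Q$, namely a
Salem polynomial of degree $22$. See \cite{Br}, which completes work of
\cite{EO} and others. The second is strong approximation \cite{We}, \cite{No}:
if $G$ is a simply connected, absolutely almost simple group over $\Q$, then a
Zariski dense subgroup of an arithmetic subgroup of $G(\Q)$ has open closure in
the group $G(\mathbb A_f)$ of finite adelic points.

Let $\Gamma$ be the image of $\Aut(S)$ in the orthogonal group of $N$.

\begin{lemma}\label{dense}
The Zariski closure of $\Gamma$ contains $\SO(N_\Q)$.
\end{lemma}

\begin{proof}
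By the first result just quoted, $N_\Q$ is an irreducible $\Gamma$-module, so
the orbit of $F$ spans it. The class $\eta$ of Lemma \eqref{class} lies in
$F^\perp$ and is not a multiple of $F$, so $\eta^2<0$. By \eqref{transvection},
$$
  (T_\eta-1)^2\lambda=-\eta^2\,(\lambda\cdot F)\,F,\qquad\lambda\in N_\R .
$$
An invariant subspace of $N_\R$ therefore either contains $F$ or is orthogonal
to $F$. In the first case it is $N_\R$, and in the second it is zero. Thus
$N_\R$ is irreducible.

It is known that an irreducible subgroup of $O(1,21)$ has Zariski closure
containing $\SO(1,21)$ \cite{BH}; we recall the argument. The group $H$ of real
points of the closure is reductive. By Mostow's theorem it is stable under the
Cartan involution attached to some vector $e$ with $e^2>0$. So
$H=H_e\exp(e\wedge W)$, where $H_e$ is the stabilizer of $\R e$ and
$W\subset e^\perp$ is an $H_e$-stable subspace. Then $\R e\oplus W$ is
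$H$-stable, so $W=e^\perp$. The space $e\wedge e^\perp$ generates the
orthogonal Lie algebra, which proves the lemma.
\end{proof}

Put $G=\Spin(N_\Q)$ and $N_\ell=N\otimes\Z_\ell$. For the rest of this section
$\ell$ runs over all primes, including $p$. Commutators of elements of
$\SO(N_\Q)$ lift to $G(\Q)$. Hence the inverse image $\tilde\Gamma$ of $\Gamma$
in $G(\Q)$ is Zariski dense, and it preserves $N$. By strong approximation, the
closure of $\tilde\Gamma$ contains a compact open subgroup
$\mathcal K=\prod_\ell\mathcal K_\ell$ of $G(\mathbb A_f)$. Thus:
\begin{equation}\label{approx}
  \text{every non-empty open subset of $\mathcal K$ meets $\tilde\Gamma$.}
\end{equation}
Each $\mathcal K_\ell$ preserves $N_\ell$. Fix a finite set of primes $\Sigma$,
containing $2$, such that $N_\ell$ is unimodular and
$\mathcal K_\ell=\Spin(N_\ell)$ for $\ell\notin\Sigma$. Fix also a gluing datum
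$(\iota_0,\iota_1,n_0,n_1,C)$, as provided by Theorem \eqref{exists}.

\begin{lemma}\label{moveinv}
There is a conjugate $\iota_1'$ of $\iota_1$ in $\Aut(S)$ such that the lattice
$M'=M(\iota_0)+M(\iota_1')$ has finite index in $N$, and
$[C]\in M'\otimes\Z_\ell$ for all $\ell\in\Sigma$.
\end{lemma}

\begin{proof}
Since $n_1^2<0$, the space $W=n_1^\perp\subset N_\Q$ is non-degenerate of
dimension $21$. It contains the non-degenerate subspace $N_\Q^{\iota_1}$ of
dimension $10$, and the subspace $N_\Q^{\iota_0}\cap W$ of dimension at most
$10$. By Witt's theorem, the orbit of $N_\Q^{\iota_1}$ under the algebraic
group $\Spin(W)$ is dense in the Grassmannian of $10$-planes in $W$. The
condition
\begin{equation}\label{transverse}
  N^{\iota_0}_\Q\cap\gamma N^{\iota_1}_\Q=0
\end{equation}
therefore defines a non-empty Zariski open subset of $\Spin(W)$.

Let $\ell\in\Sigma$. The open subgroup
$\mathcal K_\ell\cap\Spin(W)(\Q_\ell)$ is Zariski dense in $\Spin(W)$, so it
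contains an element $\gamma_\ell$ satisfying \eqref{transverse} over $\Q_\ell$.
Taking orthogonal complements, we see that
$$
  M_\ell=M(\iota_0)\otimes\Z_\ell+\gamma_\ell\bigl(M(\iota_1)\otimes\Z_\ell\bigr)
$$
contains $\ell^{e}N_\ell$ for some $e$. It contains $[C]=n_0+n_1$ because
$\gamma_\ell$ fixes $n_1$. By Nakayama's lemma, $M_\ell$ does not change when
$\gamma_\ell$ is replaced by an element of $\mathcal K_\ell$ with the same
action on $N/\ell^{e+1}N$.

By \eqref{approx}, some $\gamma\in\tilde\Gamma$ satisfies these congruences for
all $\ell\in\Sigma$. Choose an automorphism of $S$ which acts on $N$ as
$\gamma$, and let $\iota_1'$ be the conjugate of $\iota_1$ by it. Then
$M(\iota_1')=\gamma M(\iota_1)$, so $M'\otimes\Z_\ell=M_\ell$ for
$\ell\in\Sigma$.
\end{proof}

Since $M'$ has finite index, the sum
$J=N_\Q^{\iota_0}+N_\Q^{\iota_1'}$ is direct, and has dimension $20$.

\begin{lemma}\label{movecurve}
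There is a smooth rational curve $C'\subset S$ with $[C']\in M'$ and
$[C']\notin J$.
\end{lemma}

\begin{proof}
For each prime $\ell$ consider the open set
$$
  \mathcal U_\ell=\{\,\delta\in\mathcal K_\ell\mid
     \delta[C]\in M'\otimes\Z_\ell\,\}.
$$
It is all of $\mathcal K_\ell$ unless $\ell$ divides the index of $M'$. For
$\ell\in\Sigma$ it contains the identity, by Lemma \eqref{moveinv}.

Let $\ell\notin\Sigma$. Since $\ell$ is odd, $M(\iota_0)\otimes\Z_\ell$ is the
anti-invariant part of $N_\ell$. It is unimodular of rank $12$, and so contains
a vector of square $-2$. By Witt's theorem over $\Z_\ell$, an isometry of
$N_\ell$ carries $[C]$ to this vector. The orthogonal complement of $[C]$ is
unimodular of rank $21$ and represents every unit. Composing with reflections
which fix $[C]$, we can therefore make the determinant and the spinor norm of
the isometry trivial. It then lifts to $\Spin(N_\ell)=\mathcal K_\ell$. Thus
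every $\mathcal U_\ell$ is non-empty.

The set $\mathcal U_2$ is Zariski dense in $G$, and the $G$-orbit of $[C]$
spans $N_\Q$. So the condition $\delta[C]\notin J\otimes\Q_2$ defines a
non-empty open subset $\mathcal U_2'$ of $\mathcal U_2$. By \eqref{approx},
there is an element $\delta\in\tilde\Gamma$ in
$\mathcal U_2'\times\prod_{\ell\neq2}\mathcal U_\ell$. Let $C'$ be the image of
$C$ under an automorphism of $S$ which acts on $N$ as $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{main}]
Write $[C']=n_0'+n_1'$ with $n_0'\in M(\iota_0)$ and $n_1'\in M(\iota_1')$. The
plane $J^\perp$ consists of the vectors which are anti-invariant under both
involutions. It is negative definite by Lemma \eqref{enriques}, so it maps
isomorphically onto $N_\Q/J$. The lattice $2(N\cap J^\perp)$ spans $J^\perp$
and lies in $M(\iota_0)\cap M(\iota_1')$.

The image of $[C']$ in the plane $N_\Q/J$ is non-zero. We can therefore choose
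$\lambda\in2(N\cap J^\perp)$ such that $[C']$ and $n_0'+\lambda$ form a basis
of $N_\Q/J$. Then $n_0'+\lambda$ and $n_1'-\lambda$ also form a basis of
$N_\Q/J$. Hence
$$
  (\iota_0,\ \iota_1',\ n_0'+\lambda,\ n_1'-\lambda,\ C')
$$
is a gluing datum which satisfies the hypothesis of Corollary
\eqref{criterion}. It is defined over a finite field $\FF_q$, together with the
choices made in \S\S2--3. By Theorem \eqref{proper} and Corollary
\eqref{criterion}, the associated threefold over $\FF_q((t))$ is a rational
six-sphere with trivial canonical bundle.
\end{proof}

\section{Characteristic Zero}

In this section $p$ is any prime, and $K$ is a finite extension of $\Q_p$ with
completed algebraic closure $\KK$.

\begin{theorem}\label{zero}
There is no rational six-sphere over a finite extension of $\Q_p$.
\end{theorem}

The obstruction comes from $p$-adic Hodge theory. For $X$ smooth and proper
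over $K$, Scholze \cite{Sc} proved that the groups $H^n(X_\KK,\Z_p)$ are
finitely generated and admit a Hodge--Tate decomposition after tensoring with
$\KK$. In particular,
\begin{equation}\label{HT}
  \dim H^n(X_\KK,\Q_p)=\sum_{i+j=n}\dim_K H^j(X,\Omega^i_X).
\end{equation}
We combine this with the following substitute for the Riemann--Roch theorem.

\begin{lemma}\label{snapper}
Let $X$ be a smooth proper threefold over $K$ with $H^2(X_\KK,\Q_p)=0$. Then
$\chi(X,L)=\chi(X,\OO_X)$ for every line bundle $L$ on $X$.
\end{lemma}

\begin{proof}
Let $P$ be a line bundle on $X_{K'}$, where $K'/K$ is finite. It extends to a
line bundle on some flat formal model of $X_{K'}$ \cite{Gu}. The special fiber
of this model is a proper scheme of dimension three \cite{Lu}, and by flatness
$\chi(P^{j})$ can be computed on that fiber. By Snapper's theorem \cite{Kl},
$j\mapsto\chi(P^j)$ is a polynomial of degree at most three. It takes integer
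values, so its coefficients lie in $\frac16\Z$.

The group $H^2(X_\KK,\Z_p(1))$ is finite. Let $e$ be its order. Then the class
of $L^e$ in $H^2(X_\KK,\mu_{p^n})$ vanishes for every $n$. This group is the
direct limit of the groups $H^2(X_{K'},\mu_{p^n})$ over the finite extensions
$K'/K$ \cite{Hu}. By the Kummer sequence, $L^e$ becomes the $p^n$-th power of a
line bundle $P_n$ over some such extension. Hence
$$
  6\chi(L^{ej})=6\chi(P_n^{\,p^nj}),
$$
and the non-constant coefficients of this polynomial in $j$ are integers
divisible by $p^n$. As $n$ is arbitrary, they vanish. The polynomial
$\chi(L^j)$ is thus constant on $e\Z$, and so is constant.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{zero}]
Suppose that $X$ is a rational six-sphere over $K$. By \eqref{HT}, the groups
$H^0(X,\OO_X)$ and $H^3(X,\Omega^3_X)$ have dimension one, and all other groups
$H^j(X,\Omega_X^i)$ vanish. Hence $\chi(\OO_X)=1$ and $\chi(\Omega_X^3)=-1$.
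This contradicts Lemma \eqref{snapper}.
\end{proof}

\end{document}
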